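\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dv}{div}

\title[Singular boundary measures]{Equations of $p$-Laplace type with transversally independent coefficients: Failure of absolute continuity}
\author{Claude}
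\date{Autonomous unpublished manuscript}
\subjclass[2020]{35J92, 35J25, 31C45, 42B37}

\begin{document}

\begin{abstract}
By a theorem of Hofmann, Kenig, Mayboroda and Pipher, the elliptic measure of a linear divergence form operator in a half-space is absolutely continuous whenever the coefficients do not depend on the transversal variable. We show that this theorem does not extend to equations of $p$-Laplace type under the usual ellipticity conditions. For every $1<p<\infty$, in dimension five and higher, we construct a transversally independent operator with continuous coefficients, arbitrarily $C^1$-close to the $p$-Laplacian in the gradient variable, and a positive solution vanishing on a hyperplane whose boundary measure is purely singular.

\smallskip
\noindent\textsc{Keywords: $p$-Laplacian, $p$-harmonic measure, $t$-independent coefficients, singular measures, reiterated homogenization}
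\end{abstract}

\maketitle

\section{Introduction}

We consider the quasilinear equation
\begin{equation}\label{eq:main}
\dv \A(x,\nabla u)=0,\qquad (x,t)\in\R^n\times(0,1),
\end{equation}
where $\nabla$ and $\dv$ act in all $n+1$ variables, but $\A$ does not depend on $t$. The field $\A(x,\zeta)$ is homogeneous of degree $p-1$ in $\zeta$ and satisfies the standard conditions
\begin{equation}\label{eq:ell}
D_\zeta\A(x,\zeta)\,v\cdot v\ge C^{-1}|\zeta|^{p-2}|v|^2,\qquad |D_\zeta\A(x,\zeta)|\le C|\zeta|^{p-2}.
\end{equation}
A positive solution that vanishes on $\{t=0\}$ becomes a subsolution when it is extended by zero. Its Riesz measure $\mu=\dv\A(x,\nabla u)$ lives on $\{t=0\}$, and we call it the boundary measure of $u$. For the $p$-Laplacian it is often called a $p$-harmonic measure. The question studied here is whether $\mu$ has to be absolutely continuous with respect to Lebesgue measure on $\R^n$.

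For linear equations, $\A(x,\zeta)=B(x)\zeta$ with $B$ real, bounded, measurable and elliptic, $\mu$ is locally comparable to the elliptic measure of the transposed operator. This measure is known to be an $A_\infty$ weight, and hence absolutely continuous,
\begin{itemize}
\item[(i)] when $B$ is symmetric, by Jerison and Kenig \cite{JK},
\item[(ii)] when $n=1$, by Kenig, Koch, Pipher and Toro \cite{KKPT},
\item[(iii)] in general, by Hofmann, Kenig, Mayboroda and Pipher \cite{HKMP}.
\end{itemize}
Independence of $t$ cannot simply be dropped: Caffarelli, Fabes and Kenig \cite{CFK} and Modica and Mortola \cite{MM} found continuous $t$-dependent coefficients with singular elliptic measure. The proof of (i) uses a Rellich identity, which is also available for nonlinear equations of variational form, see Remark \ref{rmk:rellich}. The proof of (iii) uses the solution of the Kato square root problem \cite{AHLMT}.

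Our objective is to show that (iii) has no counterpart under \eqref{eq:ell}. Let $n\ge4$, $1<p<\infty$ and $\varepsilon>0$. We construct a field $\A$, continuous in $x$ and of class $C^1$ in $\zeta\neq0$, such that
\[
\bigl|D_\zeta\A(x,\zeta)-D_\zeta(|\zeta|^{p-2}\zeta)\bigr|\le\varepsilon|\zeta|^{p-2},
\]
and such that the periodic solution of \eqref{eq:main} with values $0$ on $\{t=0\}$ and $1$ on $\{t=1\}$ has a nonzero, purely singular boundary measure. This is Theorem \ref{thm:main}. For $p=2$ the equation is a small uniformly elliptic perturbation of Laplace's equation. We know of no earlier example of this kind. The result has two limitations. We say nothing about $n\le3$, and nothing about fields for which $D_\zeta\A$ is H\"older continuous in $\zeta$.

The mechanism is as follows. Suppose that the coefficients oscillate on many separated scales. At height $t$, the slope $\nabla_xu/u_t$ is essentially the sum of the correctors of the scales below $t$. Along a vertical line this slope performs a random walk, which for $n\ge4$ seldom comes back near its past. A nonlinear operator can therefore read the height from the slope, and imitate a dependence on $t$. The bounds \eqref{eq:ell} restrict this imitation severely, but a logarithmic gain survives. The gain is established in Section \ref{sec:walk}, and it is turned into an approximate solution in Section \ref{sec:scales}. Section \ref{sec:approx} compares approximate and true solutions, and the proof is completed in Section \ref{sec:main}.

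Several ingredients have well-known models. Our approximate boundary densities are products similar to the Riesz products in \cite{MM}, and we measure their concentration as Kakutani did in \cite{K}. The approximate solutions are those of reiterated homogenization \cite{BLP}, with each corrector switched off below its own scale, in the spirit of the change of variables in \cite{HKMP}. Lemma \ref{lm:comparison} is a nonlinear relative of the perturbation theorems in \cite{FJK,FKP}, and its test functions are of the type used in \cite{DS,Lq}. The logarithmic gain has the same origin as the logarithm in the matching theorem of Ajtai, Koml\'os and Tusn\'ady \cite{AKT}.

We also mention some related work. Lewis and Nystr\"om \cite{LN1,LN2} proved that the boundary measures of $p$-harmonic functions in Lipschitz domains are $A_\infty$ weights. Operators of $p$-Laplace type with H\"older dependence on the point are studied in \cite{LLN}. The linear $t$-independent theory has been extended to antisymmetric parts in BMO in \cite{HLMP,PPU}. The failure of Fatou's theorem for bounded solutions, for which we refer to \cite{ALV}, is a different phenomenon: it occurs already for the $p$-Laplacian, whose boundary measures on a hyperplane are absolutely continuous.

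\section{Preliminaries}

In this section we fix the notation, recall some standard facts about solutions, and introduce the operators that we will use.

\subsection{Notation}
Throughout, $n\ge4$ and $1<p<\infty$. We put $\T=\R^n/\Z^n$ and $\Omega=\T\times(0,1)$. Vectors in $\R^{n+1}$ are written as $\zeta=(\zeta_\parallel,\zeta_\perp)\in\R^n\times\R$, and $J(\zeta)=|\zeta|^{p-2}\zeta$. Constants $C,C_0,C_1,C_2$ depend only on $n$ and $p$. We fix a smooth function $\omega:\R^n\to[0,1]$ that equals $1$ on $\{|\eta|\le1\}$ and $0$ on $\{|\eta|\ge2\}$.

Let $0<\varepsilon\le\frac12\min\{1,p-1\}$. The class $\M_\varepsilon$ consists of the continuous maps $\A:\T\times\R^{n+1}\to\R^{n+1}$ such that $\A(x,s\zeta)=|s|^{p-2}s\A(x,\zeta)$ for $s\neq0$, the derivative $D_\zeta\A$ exists and is continuous where $\zeta\ne0$, and
\[
|D_\zeta\A(x,\zeta)-DJ(\zeta)|\le\varepsilon|\zeta|^{p-2}.
\]
Such maps satisfy \eqref{eq:ell}, and consequently
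\begin{equation}\label{eq:mon}
\begin{aligned}
(\A(x,\zeta)-\A(x,\zeta'))\cdot(\zeta-\zeta')&\ge C^{-1}(|\zeta|+|\zeta'|)^{p-2}|\zeta-\zeta'|^2,\\
|\A(x,\zeta)-\A(x,\zeta')|&\le C(|\zeta|+|\zeta'|)^{p-2}|\zeta-\zeta'|.
\end{aligned}
\end{equation}

\subsection{Solutions and boundary measures}
For $\A\in\M_\varepsilon$, let $u_\A\in W^{1,p}(\Omega)$ be the unique weak solution of \eqref{eq:main} with $u_\A=0$ on $\{t=0\}$ and $u_\A=1$ on $\{t=1\}$. We have $0<u_\A<1$ in $\Omega$. The energy of $u_\A$, and a H\"older norm of $u_\A$ on $\overline\Omega$, are bounded in terms of $n$ and $p$. See \cite[Chapters 3 and 6]{HKM}. The boundary measure $\mu_\A$ is the nonnegative measure on $\T$ determined by
\begin{equation}\label{eq:mu}
\int_\T\psi(x,0)\dd\mu_\A=-\int_\Omega\A(x,\nabla u_\A)\cdot\nabla\psi
\end{equation}
for smooth $\psi$ vanishing on $\{t=1\}$, see \cite[Chapter 21]{HKM}. Its total mass is $\int_\Omega\A(x,\nabla u_\A)\cdot\nabla u_\A>0$.

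If in addition $\A(\cdot,\zeta)$ is Lipschitz, uniformly for $|\zeta|=1$, then $u_\A\in C^1(\overline\Omega)$ by \cite[Theorem 1]{Li}. In that case $\dd\mu_\A=\A_\perp(x,\nabla u_\A(x,0))\dd x$.

\begin{lemma}\label{lm:stability}
Let $\A_j,\A\in\M_\varepsilon$, and suppose that $\A_j\to\A$ uniformly on $\T\times\{|\zeta|=1\}$. Then $u_{\A_j}\to u_\A$ uniformly, and $\mu_{\A_j}\to\mu_\A$ weakly.
\end{lemma}
\begin{proof}
Write $u_j=u_{\A_j}$ and $u=u_\A$. Testing both equations with $u_j-u$ and using \eqref{eq:mon}, we find
\[
\int_\Omega(|\nabla u_j|+|\nabla u|)^{p-2}|\nabla u_j-\nabla u|^2\le C\int_\Omega|\A_j(x,\nabla u)-\A(x,\nabla u)|\,|\nabla u_j-\nabla u|\to0.
\]
Since the energies are bounded, $u_j\to u$ in $W^{1,p}(\Omega)$. The claims follow from the H\"older bound and from \eqref{eq:mu}.
\end{proof}

\subsection{A family of operators}
Let $0<r<\frac1{10}$. Consider continuous functions $c:\T\to\R^n$ and $\beta:\T\times\R^n\to\R$, with $\nabla_\eta\beta$ continuous and $\beta(x,0)=0$, such that
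\[
[c,\beta]:=\sup|c|+\sup|\nabla_\eta\beta|\le r^2 .
\]
The associated operator is the homogeneous field given by
\[
\A(x,(\eta,1))=\omega(\eta/r)\bigl(\eta-c(x),\,1+\beta(x,\eta)\bigr)+\bigl(1-\omega(\eta/r)\bigr)J(\eta,1),
\]
and by $\A=J$ where $\zeta_\perp=0$. For $|\eta|\le2r$, the difference $(\eta-c,1+\beta)-J(\eta,1)$ is at most $Cr^2$, and its $\eta$-derivative is at most $Cr$. Given $\varepsilon$, we may therefore fix $r$ so that all these operators belong to $\M_\varepsilon$. They satisfy
\begin{equation}\label{eq:form}
\A(x,\tau(\eta,1))=\tau^{p-1}\bigl(\eta-c(x),\,1+\beta(x,\eta)\bigr)\qquad\text{for }\tau>0,\ |\eta|\le r.
\end{equation}
For two of them we have
\begin{equation}\label{eq:close}
|\A'(x,\zeta)-\A(x,\zeta)|\le C\,[c'-c,\beta'-\beta]\,|\zeta|^{p-1}.
\end{equation}

\section{Approximate solutions}\label{sec:approx}

We begin with an elementary inequality. There is $e_0=e_0(n,p)\in(0,\frac14)$ such that, if $\zeta'\neq0$, $0\le e\le e_0$ and $|\Sigma-\A(x,\zeta')|\le e|\zeta'|^{p-1}$, then for every $\zeta$
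\begin{equation}\label{eq:young}
(\A(x,\zeta)-\Sigma)\cdot(\zeta-\zeta')\ge-Ce^2|\zeta'|^p .
\end{equation}
Indeed, by \eqref{eq:mon} the left-hand side is at least
\[
C^{-1}(|\zeta|+|\zeta'|)^{p-2}|\zeta-\zeta'|^2-e|\zeta'|^{p-1}|\zeta-\zeta'|.
\]
If $|\zeta-\zeta'|\le|\zeta'|$, then $|\zeta|+|\zeta'|$ is comparable to $|\zeta'|$ and Young's inequality applies. Otherwise $|\zeta|+|\zeta'|$ is comparable to $|\zeta-\zeta'|$, and the expression is nonnegative for small $e_0$.

For a measurable function $e$ on $(0,1]$ we put
\[
\|e\|_*=\sup|e|+\Bigl(\int_0^1e(t)^2\frac{\dd t}{t}\Bigr)^{1/2}.
\]

\begin{definition}\label{def:conf}
A configuration $\Scal=(c,\beta,V,\Sigma,e)$ consists of smooth coefficients $c,\beta$ with associated operator $\A$, a smooth function $V$ and a smooth vector field $\Sigma$ on $\overline\Omega$, and a function $e\ge0$ on $(0,1]$, with the following properties.
\begin{itemize}
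\item[(a)] $[c,\beta]<r^2$, and there is $\rho>0$ such that $\beta(x,\eta)=0$ for $|\eta|\le\rho$.
\item[(b)] $\dv\Sigma=0$, $V_t>0$, $|\nabla_xV|\le rV_t$ and $tV_t\le2V$.
\item[(c)] $|\Sigma-\A(x,\nabla V)|\le e(t)V_t^{p-1}$, with $\sup e<e_0$ and $\|e\|_*<\infty$.
\item[(d)] There are $t_0\in(0,1)$ and a smooth $\lambda:\T\to(0,\infty)$ such that, with $m=\lambda^{p-1}$,
\[
V=\lambda t,\qquad \Sigma=\bigl(-mc,\;m+t\dv_x(mc)\bigr)\qquad\text{for }0\le t\le t_0.
\]
\end{itemize}
We call $m$ the density of $\Scal$.
\end{definition}

The simplest configuration is $c=0$, $\beta=0$, $V=t$, $\Sigma=(0,1)$, $e=0$. For any configuration, $u_\A\in C^1(\overline\Omega)$, so the quotient $q=u_\A/V$ extends continuously to $\overline\Omega$. On $\{t=0\}$ we have $\nabla u_\A=q\nabla V$, and therefore
\begin{equation}\label{eq:density}
\dd\mu_\A=q(x,0)^{p-1}m\dd x .
\end{equation}

\begin{lemma}\label{lm:comparison}
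Let $\Scal$ be a configuration, and suppose that $q\le K$ on $\{t\ge s\}$, where $K>0$ and $0<s<1$. Then for every continuous $\psi:\T\to[0,1]$
\[
\int_\T\psi\dd\mu_\A\le CK^{p-1}\Bigl(\int_\T\psi\,m\dd x+\int_\T m\dd x\int_0^se(t)^2\frac{\dd t}t\Bigr).
\]
\end{lemma}
\begin{proof}
Write $u=u_\A$ and $G(z)=\int_K^{\max\{z,K\}}w^{-p}\dd w$. The vector field
\[
X=G(q)\,\A(x,\nabla u)-\log^+(q/K)\,\Sigma
\]
is continuous on $\overline\Omega$ and vanishes for $t\ge s$. Both $\A(x,\nabla u)$ and $\Sigma$ are divergence free, and $\nabla q=(\nabla u-q\nabla V)/V$. By homogeneity,
\[
\dv X=\frac{\mathbf 1_{\{q>K\}}}{V}\Bigl(\A\bigl(x,\tfrac{\nabla u}{q}\bigr)-\Sigma\Bigr)\cdot\Bigl(\frac{\nabla u}{q}-\nabla V\Bigr).
\]
Properties (b), (c) and \eqref{eq:form} give $\Sigma_\perp\ge\frac12V_t^{p-1}$. Together with \eqref{eq:young}, this yields
\[
\dv X\ge-Ce^2\frac{|\nabla V|^p}{V}\ge-Ce^2\frac{\Sigma_\perp}{t}.
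\]
Since $\dv\Sigma=0$, we have $\int_\T\Sigma_\perp(x,t)\dd x=\int_\T m\dd x$ for every $t$. We integrate over $\{s'<t<s\}$ and let $s'\to0$ to obtain
\[
\int_\T X_\perp(x,0)\dd x\le C\int_\T m\dd x\int_0^se^2\frac{\dd t}{t}.
\]
On $\{t=0\}$ we have $X_\perp=\Theta(q/K)\,m$, where $\Theta(z)=0$ for $z\le1$ and
\[
\Theta(z)=\frac{z^{p-1}-1}{p-1}-\log z\qquad\text{for }z\ge1.
\]
Now $\Theta\ge0$, and $\Theta(z)\ge z^{p-1}/C$ for $z\ge2$. Hence $q^{p-1}\psi\le CK^{p-1}(\psi+\Theta(q/K))$, and the lemma follows from \eqref{eq:density}.
\end{proof}

\section{Lipschitz functions along a random walk}\label{sec:walk}

The next lemma is the only place where the assumption $n\ge4$ is used.

\begin{lemma}\label{lm:walk}
Let $z_1,z_2,\dots$ be independent and uniformly distributed on $[-1,1]^n$, and let $S_l=z_1+\dots+z_l$. For $0<\alpha<1$ and every integer $L\ge1$,
\[
\Pb\bigl(|S_l|<\alpha\sqrt l\ \text{ for some }1\le l\le2^L\bigr)\le CL\alpha^2 .
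\]
\end{lemma}
\begin{proof}
Fix an integer $0\le\nu\le L$, and put $\varrho=\alpha2^{(\nu+1)/2}$ and $j_0=\lfloor\varrho^2\rfloor\le2^{\nu+1}$. Let $B$ be the event that $|S_l|\le\varrho$ for some $2^\nu\le l<2^{\nu+1}$. By Chebyshev's inequality, $\Pb(|S_j|\le\sqrt n\varrho)\ge\frac23$ for $0\le j\le j_0$. The density of $S_l$ is at most $Cl^{-n/2}$. Applying the Markov property at the first time that realizes $B$, we get
\[
\tfrac23(j_0+1)\Pb(B)\le\sum_{l=2^\nu}^{2^{\nu+2}}\Pb\bigl(|S_l|\le(1+\sqrt n)\varrho\bigr)\le C2^\nu\alpha^n .
\]
As $j_0+1\ge\alpha^22^{\nu+1}$, we have $\Pb(B)\le C\alpha^{n-2}\le C\alpha^2$. It remains to sum over $\nu$.
\end{proof}

We now regard $\T^N$, with points $y=(y_1,\dots,y_N)$, as a probability space. The operator $\E_k$ integrates out $y_{k+1},\dots,y_N$, and $\E=\E_0$.

\begin{proposition}\label{prop:block}
For every $0<\kappa<\frac1{10}$ there are an integer $N$, smooth functions $\varphi_k(y_1,\dots,y_k)$ for $1\le k\le N$, and a smooth function $b$ on $\T^N\times\R^n$ with the following properties. Put
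\[
\delta=\frac{\kappa}{\sqrt N},\qquad d_k=\nabla_{y_k}\varphi_k,\qquad \xi_k=\sum_{j>k}d_j,\qquad b_k(y)=b(y,\xi_k(y)).
\]
\begin{itemize}
\item[(i)] $|\varphi_k|+|d_k|+|\nabla_{y_k}d_k|\le\delta$ for $1\le k\le N$, and $|\xi_k|\le\kappa$ for $0\le k\le N$.
\item[(ii)] $|b|+|\nabla_\eta b|\le\kappa$, the function $b$ vanishes near $\T^N\times\{0\}$, and $b_0=b_N=0$.
\item[(iii)] The function
\[
g=\prod_{k=1}^N\frac{1+\E_kb_k}{1+\E_{k-1}b_k}
\]
satisfies $\E g=1$ and $\E\sqrt g<0.98$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $N=2^L$, where $L\ge2$ will be chosen large. We first ignore the requirement of smoothness.

\emph{Step 1. The walk.} Let $h$ be the $1$-periodic function with $h(s)=4|s|-1$ for $|s|\le\frac12$. It has mean zero, so $\Phi(v)=\sum_{i=1}^n\int_0^{v^i}h$ is a $C^{1,1}$ function on $\T$. Put $z_k=\nabla\Phi(y_k)$, and let $\sigma_k$ be the sign of the first coordinate of $y_k$, taken in $(-\frac12,\frac12)$. The $z_k$ are uniform on $[-1,1]^n$, and the $\sigma_k$ are symmetric signs. Since $h$ is even, all these variables are independent.

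With $R=\sqrt{2nN}$ and $\delta_0=\delta/C_0$, we define $\tilde S_0=0$ and
\[
\tilde S_k=\tilde S_{k-1}+\omega(\tilde S_{k-1}/R)\,z_k,\qquad \varphi_k=\delta_0\,\omega(\tilde S_{k-1}/R)\,\Phi(y_k).
\]
Then $|\tilde S_k|\le3R$ and $\xi_k=\delta_0(\tilde S_N-\tilde S_k)$. Thus (i) holds if $C_0$ is large. By Kolmogorov's maximal inequality, with probability at least $\frac56$ we have $\tilde S_k=S_k$ for all $k$.

Let $\G$ be the set of indices $k\in[N/4,3N/4]$ such that
\[
|\tilde S_k-\tilde S_l|\ge\alpha\sqrt{|k-l|}\qquad\text{for all }0\le l\le N .
\]
This set depends only on $z=(z_1,\dots,z_N)$. We apply Lemma \ref{lm:walk} forward and backward from time $k$. With $\alpha=c_1L^{-1/2}$ and a small $c_1=c_1(n)\in(0,1)$, this gives
\begin{equation}\label{eq:good}
\Pb(k\in\G)\ge\tfrac12\qquad\text{for }N/4\le k\le3N/4.
\end{equation}

\emph{Step 2. A H\"older function of the time.} For $1\le\nu\le L$ and $i\in\Z$, let
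\[
T_{\nu,i}(k)=(1-|2^{-\nu}k-i|)_+,\qquad Z_{\nu,i}=2^{-\nu/2}\sum_{j\in\G}T_{\nu,i}(j)\,\sigma_j .
\]
With $\theta(s)=\max\{-4,\min\{s,4\}\}$, put
\[
f_k=\sum_{\nu=1}^L\sum_{i\in\Z}2^{\nu/2}\,T_{\nu,i}(k)\,\theta(Z_{\nu,i}).
\]
The term with index $\nu$ is bounded by $4\cdot2^{\nu/2}$, and its Lipschitz constant in $k$ is at most $8\cdot2^{-\nu/2}$. Hence
\begin{equation}\label{eq:holder}
|f_k|\le C_1\sqrt N,\qquad|f_k-f_l|\le C_1\sqrt{|k-l|}.
\end{equation}
For $k\in\G$, let $D_k=\frac12\bigl(f_k|_{\sigma_k=1}-f_k|_{\sigma_k=-1}\bigr)$. The contribution of the pair $(\nu,i)$ to $D_k$ lies in $[0,T_{\nu,i}(k)^2]$. It equals $T_{\nu,i}(k)^2$ if $|Z'_{\nu,i}|\le3$, where $Z'_{\nu,i}$ is $Z_{\nu,i}$ with the term $j=k$ removed. Given $z$, the variance of $Z'_{\nu,i}$ is at most $1$, so this happens with probability at least $\frac89$. Since $\frac12\le\sum_iT_{\nu,i}(k)^2\le1$, we conclude that
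\begin{equation}\label{eq:flip}
0\le D_k\le L,\qquad \E[D_k\mid z]\ge\tfrac49L\qquad\text{for }k\in\G .
\end{equation}

\emph{Step 3. A Lipschitz function of the position.} We use McShane's extension formula and set
\[
F(y,\eta)=\min\Bigl\{C_1\sqrt N,\ \min_{k\in\G}\Bigl(f_k+\frac{C_1}{\alpha\delta_0}|\eta-\xi_k|\Bigr)\Bigr\},
\]
where a minimum over the empty set is $+\infty$. By \eqref{eq:holder} and the definition of $\G$, we have $|F|\le C_1\sqrt N$ and $F(y,\xi_k)=f_k$ for $k\in\G$. Let $\varrho=\alpha\delta_0\sqrt N/4$ and
\[
b(y,\eta)=a\,\bigl(1-\omega(\eta/\varrho)\bigr)\bigl(1-\omega((\eta-\xi_0)/\varrho)\bigr)F(y,\eta).
\]
Then $|b|+|\nabla_\eta b|\le C_2a/(\alpha\delta_0)$. With $a=\kappa\alpha\delta_0/C_2$, property (ii) holds.

If $k\in\G$, then $|\xi_k|\ge2\varrho$ and $|\xi_k-\xi_0|\ge2\varrho$, so that $b_k=af_k$. If $k\notin\G$, then $b_k$ does not depend on $\sigma_k$. Averaging first over $\sigma_k$, we find
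\[
\pi_k:=\E_{k-1}[\sigma_kb_k]=a\,\E_{k-1}\bigl[\mathbf 1_{\{k\in\G\}}D_k\bigr].
\]
By \eqref{eq:good} and \eqref{eq:flip}, the sum $\Pi=\sum_k\pi_k$ satisfies $0\le\Pi\le aLN$ and $\E\Pi\ge aLN/9$. Therefore the event $B=\{\Pi\ge aLN/18\}$ has probability at least $\frac1{18}$.

\emph{Step 4. Proof of \textup{(iii)}.} We have $g=\prod_k(1+X_k)$, where
\[
X_k=\frac{\E_kb_k-\E_{k-1}b_k}{1+\E_{k-1}b_k}
\]
are martingale differences with $|X_k|\le\frac12$. In particular $\E g=1$. The sign $\sigma_k$ is a function of $y_k$ with mean zero. Thus $\pi_k=(1+\E_{k-1}b_k)\E_{k-1}[\sigma_kX_k]$, and so $\pi_k^2\le2\E_{k-1}X_k^2$. On the event $B$,
\[
Q:=\sum_{k=1}^N\E_{k-1}X_k^2\ge\frac{\Pi^2}{2N}\ge\frac{a^2L^2N}{648}\ge\frac{\kappa^4L}{C}.
\]
For $|s|\le\frac12$ we have $\sqrt{1+s}\le1+\frac s2-\frac{s^2}{16}$. Hence $\E_{k-1}\sqrt{1+X_k}\le\exp(-\frac1{16}\E_{k-1}X_k^2)$, and successive conditioning gives $\E[\sqrt g\,\exp(Q/16)]\le1$. Using this on $B$, and the Cauchy--Schwarz inequality on its complement, we obtain
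\[
\E\sqrt g\le\exp(-\kappa^4L/C)+\sqrt{17/18}.
\]
This is less than $0.98$ when $L$ is large.

\emph{Step 5. Smoothing.} We replace $\Phi$ by a mollification and recompute $\tilde S_k$, $\varphi_k$ and $\xi_k$. In the formula for $b$ we use the new $\xi_0$, and a mollification in $(y,\eta)$ of the function $F$ from Step 3. Properties (i) and (ii) and the identity $\E g=1$ persist. As the mollification parameters tend to zero, the $\xi_k$ converge uniformly. Since $F$ is bounded and uniformly Lipschitz in $\eta$, the $b_k$ converge in $L^1(\T^N)$. Thus $\E\sqrt g$ converges, and (iii) persists as well.
\end{proof}

\section{Adding finer scales}\label{sec:scales}

Here we insert the functions of Proposition \ref{prop:block} into a configuration. Each of the $N$ new scales will create an error of size $\delta$. The total cost in $\|e\|_*^2$ is then of order $N\delta^2=\kappa^2$, while the density is multiplied by $g$.

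\begin{proposition}\label{prop:step}
Let $\Scal$ be a configuration and let $\gamma>0$. There is a configuration $\Scal'$ such that
\begin{itemize}
\item[(i)] $[c'-c,\beta'-\beta]\le\gamma$, and $V'=V$ for $t\ge\gamma$,
\item[(ii)] $\|e'-e\|_*\le\gamma$,
\item[(iii)] $\int_\T m'\le\int_\T m+\gamma$ and $\int_\T\sqrt{m'}\le0.99\int_\T\sqrt m$.
\end{itemize}
\end{proposition}
\begin{proof}
We may assume that $\gamma<\min\{r^2-[c,\beta],\,e_0-\sup e\}$. Three parameters will be chosen, in this order: a small $\ell_0<\frac12\min\{t_0,\gamma\}$, a small $\kappa<\min\{\rho,r,\gamma/2\}$, and a large integer $M$. We take $N$, $\varphi_k$ and $b$ from Proposition \ref{prop:block}, and put $\ell_k=M^{-k}$ for $1\le k\le N$ and $\ell_{N+1}=0$. Functions of $y$ are evaluated at
\[
y=(Mx,M^2x,\dots,M^Nx).
\]
Constants $C_*$ may depend on $\Scal$. The constant in $O(1/M)$ may depend on everything except $M$, $x$ and $t$.

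\emph{Step 1. The coefficients and the fluxes.} Let
\[
c'=c+\xi_0,\qquad\beta'(x,\eta)=\beta(x,\eta)+b(y,\eta),
\]
and let $\A'$ be the associated operator. Then $[c'-c,\beta'-\beta]\le2\kappa$, and property (a) of Definition \ref{def:conf} holds. Define
\[
\Lambda_0=1,\qquad\Lambda_k=\Lambda_{k-1}\frac{1+\E_{k-1}b_{k-1}}{1+\E_{k-1}b_k},\qquad m_k=m\Lambda_k,\qquad\lambda_k=m_k^{1/(p-1)}.
\]
The function $\Lambda_k$ depends only on $y_1,\dots,y_{k-1}$. Since $b_0=b_N=0$, we have $\Lambda_N=g$. For $0\le k\le N$ put
\[
H_k=-m_k\Bigl(c+\sum_{j\le k}d_j\Bigr),\qquad P_k=m_k(1+b_k).
\]
Because $|\xi_k|\le\min\{\rho,r\}$, formula \eqref{eq:form} gives
\begin{equation}\label{eq:flux}
\A'\bigl(x,\lambda_k(\xi_k,1)\bigr)=(H_k,P_k).
\end{equation}
Let $k\ge1$. As $|b_k-b_{k-1}|\le\kappa|d_k|\le\delta$, we have
\begin{equation}\label{eq:incr}
|\lambda_k-\lambda_{k-1}|\le C\delta\lambda_k,\qquad|H_k-H_{k-1}|+|P_k-P_{k-1}|\le C\delta m_k .
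\end{equation}
Differentiation in $x$ through the variable $y_j$ produces a factor $1/\ell_j$. Therefore
\begin{equation}\label{eq:deriv}
\ell_k|\nabla\lambda_k|=O(1/M),\qquad\ell_k|\dv_xH_k|\le C\delta m_k+O(1/M).
\end{equation}

\emph{Step 2. Horizontal corrections.} For $1\le k\le N$ we claim that there is a smooth field $W_k:\T\to\R^n$ with
\begin{equation}\label{eq:W}
\dv_xW_k=P_{k-1}-P_k+O(1/M),\qquad\ell_k^{-1}|W_k|\le C\delta m_k+O(1/M).
\end{equation}
Consider the function $D=\Lambda_{k-1}(1+b_{k-1})-\Lambda_k(1+b_k)$ on $\T^N$. It satisfies $|D|\le C\delta\Lambda_k$, and $\E_{k-1}D=0$ by the definition of $\Lambda_k$. Thus $D=\sum_{j\ge k}(\E_jD-\E_{j-1}D)$, where the $j$-th term depends only on $y_1,\dots,y_j$ and has mean zero in $y_j$. Put
\[
w_j=\nabla_{y_j}\Delta_{y_j}^{-1}(\E_jD-\E_{j-1}D),\qquad W_k=m\sum_{j\ge k}\ell_jw_j .
\]
The kernel of $\nabla\Delta^{-1}$ on $\T$ is integrable, and $\Lambda_k$ does not depend on $y_k,\dots,y_N$. Hence $|w_k|\le C\delta\Lambda_k$. In $\dv_x(m\ell_jw_j)$, all derivatives other than those in $y_j$ contribute $O(1/M)$. This proves \eqref{eq:W}.

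\emph{Step 3. Gluing.} For $0\le k\le N$ let
\[
V_k=\lambda_k\Bigl(t+\sum_{j>k}\ell_j\varphi_j\Bigr),\qquad\Psi_k=-tH_k+\sum_{j>k}W_j,
\]
and let $V_{-1}=V$. For a smooth field $\Psi(x,t)\in\R^n$, the field
\[
\Sigma[\Psi]=(-\partial_t\Psi,\;m_N+\dv_x\Psi)
\]
is divergence free. Since $P_N=m_N$, we get from \eqref{eq:W}
\begin{equation}\label{eq:Sk}
\Sigma[\Psi_k]=\bigl(H_k,\;P_k-t\dv_xH_k+R_k(x)\bigr),\qquad R_k=O(1/M),\quad R_N=0 .
\end{equation}
In particular $\Sigma[\Psi_0]=\Sigma+(0,R_0)$ for $t\le t_0$.

Fix a smooth $\chi:\R\to[0,1]$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$, and let $\chi_k=\chi(t/\ell_k)$. We define
\[
V'=V_N+\sum_{k=0}^N\chi_k(V_{k-1}-V_k),\qquad\Psi=\Psi_N+\sum_{k=1}^N\chi_k(\Psi_{k-1}-\Psi_k).
\]
We let $\Sigma'=\Sigma[\Psi]$ for $t\le t_0$, and $\Sigma'=\Sigma+(0,R_0)$ for $t\ge2\ell_1$. The two definitions agree on the overlap, so $\Sigma'$ is smooth and divergence free. We have $V'=V$ for $t\ge2\ell_0$, which completes the proof of (i). For $t\le\ell_N$,
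\begin{equation}\label{eq:bottom}
V'=\lambda_Nt,\qquad\Sigma'=\bigl(-m_Nc',\;m_N+t\dv_x(m_Nc')\bigr).
\end{equation}
This is property (d), with $m'=m_N=mg$.

\emph{Step 4. The error.} We look for $\tilde e\ge0$ such that
\[
|\Sigma'-\A'(x,\nabla V')|\le(e+\tilde e)\,(V'_t)^{p-1}.
\]
Note that $V_t$ and the $\lambda_k$ are bounded below independently of $M$.

For $t\ge\ell_0$ we have $V'-V=(1-\chi_0)\lambda\sum_j\ell_j\varphi_j$. Hence $V'_t=V_t+O(1/M)$ and $|\nabla V'-\nabla V|\le\kappa V_t+O(1/M)$. By \eqref{eq:mon} and \eqref{eq:close}, we can take $\tilde e=C\kappa+O(1/M)$.

For $2\ell_1\le t\le\ell_0$ we have $V'=V_0$, and $\nabla V'=\lambda(\xi_0,1)+(t\nabla\lambda,0)+O(1/M)$. By \eqref{eq:mon}, \eqref{eq:flux} and \eqref{eq:Sk}, we can take $\tilde e=C_*t+O(1/M)$.

Now let $1\le k\le N$ and $2\ell_{k+1}\le t\le2\ell_k$. Then
\[
V'=V_k+\chi_k(V_{k-1}-V_k),\qquad\Psi=\Psi_k+\chi_k(\Psi_{k-1}-\Psi_k).
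\]
By \eqref{eq:deriv}, $\nabla V_j=\lambda_j(\xi_j,1)+O(1/M)$ for $j=k-1,k$. The cutoff $\chi_k$ matters only for $\ell_k\le t\le2\ell_k$. In that range
\begin{align*}
V_{k-1}-V_k&=(\lambda_{k-1}-\lambda_k)t+\lambda_{k-1}\ell_k\varphi_k+\ell_k\,O(1/M),\\
\Psi_{k-1}-\Psi_k&=t(H_k-H_{k-1})+W_k .
\end{align*}
By \eqref{eq:incr}, \eqref{eq:deriv} and \eqref{eq:W}, we have there
\begin{align*}
\bigl|\nabla\bigl(\chi_k(V_{k-1}-V_k)\bigr)\bigr|&\le C\delta\lambda_k+O(1/M),\\
\bigl|\Sigma[\Psi]-\Sigma[\Psi_k]\bigr|&\le C\delta m_k+O(1/M).
\end{align*}
Combining this with \eqref{eq:deriv} and \eqref{eq:Sk}, we obtain in the whole range $2\ell_{k+1}\le t\le2\ell_k$
\begin{equation}\label{eq:layer}
\frac{|\nabla V'-\lambda_k(\xi_k,1)|}{\lambda_k}+\frac{|\Sigma'-(H_k,P_k)|}{m_k}\le C\delta\frac t{\ell_k}+O(1/M).
\end{equation}
By \eqref{eq:mon} and \eqref{eq:flux}, we can take $\tilde e=C\delta t/\ell_k+O(1/M)$. For $t\le\ell_N$, formulas \eqref{eq:bottom} and \eqref{eq:deriv} give the better value $\tilde e=(C\delta+O(1/M))\,t/\ell_N$.

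Adding up these contributions and using $N\delta^2=\kappa^2$, we arrive at
\begin{align*}
\sup\tilde e&\le C\kappa+C_*\ell_0+O(1/M),\\
\int_0^1\tilde e^{\,2}\frac{\dd t}t&\le C\kappa^2\bigl(1+\log(1/\ell_0)\bigr)+C_*\ell_0^2+O(1/M)^2\log M .
\end{align*}
Choosing $\ell_0$, $\kappa$ and $M$ in turn, we make $\|\tilde e\|_*\le\gamma$. With $e'=e+\tilde e$, this gives (ii) and property (c).

It remains to check the inequalities in (b) for $t\le2\ell_0$. Let $k\in\{0,\dots,N\}$ be such that $2\ell_{k+1}\le t\le2\ell_k$. The formulas above, together with $|\sum_{j>k}\ell_j\varphi_j|\le\delta t$, show that
\[
\Bigl|\frac{V'}{\lambda_kt}-1\Bigr|+\Bigl|\frac{\nabla V'}{\lambda_k}-(0,1)\Bigr|\le C\kappa+C_*\ell_0+O(1/M).
\]
Thus (b) holds when the right-hand side is small enough.

\emph{Step 5. The density.} For every continuous function $f$ on $\T\times\T^N$,
\[
\lim_{M\to\infty}\int_\T f(x,Mx,\dots,M^Nx)\dd x=\int_\T\E f(x,\cdot)\dd x,
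\]
as one checks on trigonometric polynomials. Hence $\int m'\to\int m$ and $\int\sqrt{m'}\to\E\sqrt g\int\sqrt m$. By Proposition \ref{prop:block}(iii), the two inequalities in (iii) hold for large $M$.
\end{proof}

Choose $k$ with $0.99^k\int\sqrt m\le\gamma$, and apply the proposition $k$ times with $\gamma/k$ in place of $\gamma$. This gives the following statement.

\begin{corollary}\label{cor:step}
In Proposition \ref{prop:step} we may require in addition that $\int_\T\sqrt{m'}\le\gamma$.
\end{corollary}

\section{Singularity of the boundary measure}\label{sec:main}

We are now ready for the main result.

\begin{theorem}\label{thm:main}
Let $n\ge4$, $1<p<\infty$ and $0<\varepsilon\le\frac12\min\{1,p-1\}$. There is a $t$-independent operator $\A\in\M_\varepsilon$ such that the boundary measure $\mu_\A$ of the positive solution $u_\A$ is nonzero and is carried by a set of Lebesgue measure zero.
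\end{theorem}

Extending $\A$ and $u_\A$ periodically gives the example described in the introduction. We first transfer the concentration from the density of a configuration to the true boundary measure.

\subsection{Concentration for smooth operators}

\begin{lemma}\label{lm:conc}
Let $\Scal$ be a configuration and let $\gamma>0$. There are a configuration $\Scal'$ with $[c'-c,\beta'-\beta]<\gamma$ and a continuous function $\psi:\T\to[0,1]$ such that
\[
\int_\T(1-\psi)\dd x<\gamma,\qquad\int_\T\psi\dd\mu_{\A'}<\gamma .
\]
\end{lemma}
\begin{proof}
Let $K=1+\sup_\Omega u_\A/V$, and fix $s\in(0,1)$. We take $\Scal'$ from Corollary \ref{cor:step} with a parameter $\gamma'<s$. On $\{t\ge s\}$ we have $V'=V$, and $V$ is bounded below there. By \eqref{eq:close} and Lemma \ref{lm:stability}, if $\gamma'$ is small then $u_{\A'}/V'\le K$ on $\{t\ge s\}$.

Choose a continuous $\psi:\T\to[0,1]$ that equals $1$ where $m'\le\gamma'$ and $0$ where $m'\ge2\gamma'$. Then
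\[
\int_\T(1-\psi)\le\frac1{\sqrt{\gamma'}}\int_\T\sqrt{m'}\le\sqrt{\gamma'},\qquad\int_\T\psi\,m'\le2\gamma'.
\]
Lemma \ref{lm:comparison}, applied to $\Scal'$, gives
\[
\int_\T\psi\dd\mu_{\A'}\le CK^{p-1}\Bigl(\gamma'+\Bigl(1+\int_\T m\Bigr)\Bigl(\gamma'^2+\int_0^se^2\frac{\dd t}t\Bigr)\Bigr).
\]
The number $K$ depends on neither $s$ nor $\gamma'$, and $\|e\|_*<\infty$. It suffices to choose first $s$ and then $\gamma'$ small.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}
Let $\Scal_0$ be the configuration with $c=0$, $\beta=0$ and $V=t$. We use Lemma \ref{lm:conc} inductively to choose configurations $\Scal_j$, with operators $\A_j$, and continuous functions $\psi_j:\T\to[0,1]$ such that
\[
[c_j-c_{j-1},\beta_j-\beta_{j-1}]<2^{-j},\qquad\int_\T(1-\psi_j)\dd x<2^{-j},
\]
and
\begin{equation}\label{eq:ind}
\int_\T\psi_i\dd\mu_{\A_j}<2^{-i}\qquad\text{for }1\le i\le j .
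\end{equation}
At step $j$, the lemma provides \eqref{eq:ind} for $i=j$. The strict inequalities for $i<j$ hold for $\A_{j-1}$. By Lemma \ref{lm:stability}, they remain true for $\A_j$ if the lemma is applied with a small enough $\gamma$.

The functions $c_j$ and $\nabla_\eta\beta_j$ converge uniformly, and $\beta_j(x,0)=0$. The limits define coefficients $c,\beta$ with $[c,\beta]\le r^2$, and with $c$, $\beta$ and $\nabla_\eta\beta$ continuous. Their operator $\A$ belongs to $\M_\varepsilon$. By \eqref{eq:close}, Lemma \ref{lm:stability} and \eqref{eq:ind},
\[
\int_\T\psi_i\dd\mu_\A\le2^{-i}\qquad\text{for every }i .
\]
The Borel--Cantelli lemma now shows that $\psi_i\to0$ almost everywhere with respect to $\mu_\A$, while $\psi_i\to1$ almost everywhere with respect to Lebesgue measure. The two measures are therefore mutually singular. Finally, $\mu_\A\ne0$, as we noted after \eqref{eq:mu}.
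\end{proof}

\begin{remark}\label{rmk:rellich}
The operators in Lemma \ref{lm:conc} are smooth for $\zeta\neq0$. So even for smooth operators there is no $A_\infty$ estimate that depends only on the constant in \eqref{eq:ell}. This is in contrast with the variational case $\A=\nabla_\zeta\mathcal F$, with $\mathcal F$ homogeneous of degree $p$. There, for a smooth solution $u=u_\A$, the Rellich identity says that $\int_\T(\A_\perp u_t-\mathcal F)\dd x$ does not depend on $t$. Its average over $t$ is controlled by the energy, and its value at $t=0$ is comparable to $\int_\T u_t^p\dd x$. This bounds the density of $\mu_\A$ in $L^{p/(p-1)}$ in terms of the ellipticity alone.
\end{remark}

\end{document}
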